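\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\def\CC{{\bf C}}
\def\RR{{\bf R}}
\def\ZZ{{\bf Z}}
\def\Cc{{\mathcal C}}
\def\Dd{{\mathcal D}}
\def\Ff{{\mathcal F}}
\def\Oo{{\mathcal O}}
\def\Uu{{\mathcal U}}
\def\Ww{{\mathcal W}}
\def\Bord{{\rm Bord}}
\def\Cob{{\rm Cob}}
\def\Tr{{\rm Tr}\,}
\def\fp{\mathop{\rm f.p.}}

\begin{document}

\title{Sewing Weyl Fermions and the Cancellation of Anomalies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Weyl fermions in any even dimension, coupled to a background metric and
gauge field, are shown to satisfy Segal's axioms if and only if the
exponentiated $\eta$-invariant is trivial on all closed manifolds of one
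dimension higher, and if and only if the determinant line bundle has no
holonomy. The theory can then be chosen unitary, with the Quillen norm as
the modulus of its partition function. The fermions of the Standard Model
are an example.
\end{abstract}

\maketitle

%% SECTION 1

\section{Introduction}

Let $d\ge2$ be even, let $G$ be a compact Lie group and let
$V=V^+\oplus V^-$ be a graded unitary representation of $G$. On a closed
Riemannian spin $d$-manifold with a $G$-connection these data define a
chiral Dirac operator $P$, whose determinant is a point of a complex line.
Segal's axioms \cite{Se,KS} ask that it be made into a number which can be
computed by cutting the manifold into pieces, with a space of states for
each hypersurface and an operator for each bordism. We prove
(Theorem~\ref{t:main}) that this is possible if and only if
\begin{equation}\label{e:eta}
\exp\big(2\pi i\,\xi(W)\big)=1
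\end{equation}
for every closed spin $(d+1)$-manifold $W$ with a $G$-connection. Here
$\xi=\frac12(\eta+\dim\ker)$ is the reduced $\eta$-invariant of the Dirac
operator coupled to $V^+$, minus that for $V^-$. We also prove that
\eqref{e:eta} is equivalent to the absence of anomalies in the traditional
sense, namely trivial holonomy of the Bismut--Freed connection in every
family. When the condition holds, the theory can be chosen unitary, its
partition function has modulus $(\det_\zeta P^*P)^{1/2}$, and it sews
exactly along every hypersurface, with no product structure. When the
condition fails, no smooth normalization of the determinant gives a theory.
The metric and gauge field are not quantized, and we cut only in
codimension one.

The starting point is Scott's splitting \cite{Sc} of the determinant line
of a partitioned manifold and of the curvature of a canonical connection
on it. For the $\zeta$-function metric and connection there are surgery
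formulas of Piazza \cite{Pi} and Bunke and Park \cite{BP}, and a gluing
formula for the determinant due to Loya and Park \cite{LP}, all with a
product structure at the cut. Mickelsson and Scott \cite{MS} used the
splitting to construct a projective functor. Ludewig and Roos \cite{LR}
constructed the twist that measures its failure to be a functor, and left
open the construction of the fermion theory itself. The free scalar field
with product collars was treated by Kandel \cite{Ka}, and the chiral
fermion in dimension two, as a conformal theory with a projective anomaly,
by Segal \cite{Se} and Tener \cite{Te}. Condition \eqref{e:eta} was
proposed as the criterion for consistency by Witten \cite{Wi16,WY}, on the
basis of the Dai--Freed theorem \cite{DF}; see also \cite{FH,GM}. As far
as we know, neither its sufficiency nor its necessity for the axioms has
been proved before. Note that the axioms do not mention
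$(d+1)$-manifolds.

The proof has an analytic part and a topological part. Each bordism
determines a line of amplitudes, and these lines compose compatibly with
the Quillen metric and the Bismut--Freed connection. If there is no
holonomy, they form a central extension of the bordism category. We show
that for even $d$ the classifying space of this category has $\pi_2=0$,
which forces the extension to split. Positivity is obtained by cutting a
double across its mirror.

%% SECTION 2

\section{Fock Modules and the Determinant Line}

Our manifolds carry a Riemannian metric, a spin structure and a principal
$G$-bundle with connection. Forgetting the metric and the connection
leaves the \emph{type} of the manifold. An object of the category $\Bord$
is a germ of a $d$-manifold along a closed cooriented hypersurface $Y$,
possibly empty. A bordism $X:Y_0\to Y_1$ is a compact $d$-manifold whose
germs along the incoming and outgoing boundary are identified with $Y_0$
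and $Y_1$. Isomorphisms of germs, on any set of components, are also
admitted as morphisms of zero length. They supply the identities and the
symmetry, so that $\Bord$ is symmetric monoidal under disjoint union.

Normalize Clifford multiplication on the spinor bundle $S$ by
$\gamma(a)^*=\gamma(a)$ and $\gamma(a)^2=|a|^2$. Let $\Gamma$ be the total
grading of $S\otimes V$, with even part $E$ and odd part $F$, and let
$P$ be the restriction to $E$ of $D=\sum\gamma(e_k)\nabla_{e_k}$. Then
$P^*=-D|_F$. In this section and the next, $P$ may be any operator of
Dirac type with an arbitrary term of order zero.

A \emph{field} is a section $u=(\psi,\varphi)$ of $E\oplus F^*$, and a
\emph{source} is a section of the dual bundle $E^*\oplus F$. Put
$\Dd u=(-P^t\varphi,P\psi)$, where $P^t$ is the formal transpose. Green's
formula on $X:Y_0\to Y_1$ reads
\begin{equation}\label{e:green}
(\Dd u,u')+(\Dd u',u)=b_{Y_1}(u,u')-b_{Y_0}(u,u'),
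\end{equation}
where
$b_Y(u,u')=\int_Y\langle\varphi',\gamma(\nu)\psi\rangle
+\langle\varphi,\gamma(\nu)\psi'\rangle$
and $\nu$ is the coorienting normal.

We use the following facts about Cauchy data \cite{See,BW,Gr}. An object
$Y$ determines, modulo smoothing operators, a pseudodifferential
projection $C$ on $H=L^2(Y,E)$, the Calder\'on projection of the incoming
side. If $X:Y_0\to Y_1$ has no closed component, then
$P:H^1(X)\to L^2(X)$ is onto and a solution is determined by its boundary
value. The closure of the space of these boundary values is the range of a
projection differing from $(1-C_0)\oplus C_1$ by a smoothing operator, and
the corresponding space for $P^t$ is its annihilator. If $Y$ cuts a closed
manifold on which $P$ is invertible, then $H$ is the direct sum of the two
Cauchy data spaces. The associated projection is, up to sign, a one-sided
boundary value on $Y\times Y$ of the kernel of $P^{-1}\gamma(\nu)$.
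Finally, for a product germ $C$ can be taken to be a spectral projection
of the tangential operator.

For a closed subspace $W\subset H$, let $\widehat W$ be the sum of $W$ and
its $b_Y$-annihilator in $L^2(Y,F^*)$. The subspaces
$\Ww=\widehat{{\rm ran}\,C}$ and $\Uu=\widehat{\ker C}$ are complementary
and isotropic. On the Hilbert exterior algebra of $\Uu$, let $\Uu$ act by
multiplication and $\Ww$ by contraction. This defines bounded odd
operators $c(u)$ with
$$c(u)c(u')+c(u')c(u)=b_Y(u,u').$$
The module is irreducible and its bounded endomorphisms are scalars.
Another choice of $C$ gives an isomorphic module, up to a shift of
grading. Indeed, after a finite rank change the two projections are
conjugate by an operator in $1+\{\text{trace class}\}$, and such an
operator is implemented by a bounded invertible one. A \emph{Fock module}
for $Y$ is a graded module isomorphic to this one or to its shift. The
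graded Hilbert tensor product of Fock modules for $Y$ and $Y'$ is a Fock
module for $Y\sqcup Y'$.

We need two standard properties \cite[Chapters 7, 10 and 12]{PS}, both
valid for any equivalent Hilbert norm on $\Uu$. First, if $W$ is the range
of a projection differing from $C$ by a smoothing operator, the vectors
annihilated by $c(\widehat W)$ form a homogeneous line, which depends
smoothly on $W$. Second, suppose that $H=W_i\oplus U_j$ for $i,j=0,1$, and
that the projections $C_{ij}$ onto $W_i$ along $U_j$ differ from $C$ by
smoothing operators. Let $v_i$ be non-zero vectors annihilated by
$\widehat W_i$, and $w_j$ non-zero functionals annihilated by
$\widehat U_j$. With $K=C_{10}-C_{00}$ and $K'=C_{01}-C_{00}$,
\begin{equation}\label{e:cr}
\frac{w_0(v_0)\,w_1(v_1)}{w_0(v_1)\,w_1(v_0)}
={\det}_F\big(C_{01}C_{10}|_{W_0}\big)={\det}_F(1+K'K).
\end{equation}
This is the expansion of the Fredholm determinant in traces of exterior
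powers, since $W_1$ is the graph of $K:W_0\to U_0$ and $U_1$ is the graph
of $-K':U_0\to W_0$.

We describe amplitudes by the Schwinger--Dyson equations they satisfy, as
in the Batalin--Vilkovisky formalism \cite{CG}. Let $\Oo(X)$ be the
algebraic exterior algebra on the $L^2$ sources over $X$. A field
$u\in H^1(X)$ acts on it by $\delta_u=\Dd u\wedge+\,\iota_u$, and by
\eqref{e:green} these operators satisfy the Clifford relations for the
form $b_{Y_1}-b_{Y_0}$. Given Fock modules $\Ff_0,\Ff_1$ for $Y_0,Y_1$,
let $L(X)$ be the span of the homogeneous linear maps $T$ from $\Oo(X)$ to
the Hilbert--Schmidt operators $\Ff_0\to\Ff_1$ such that
\begin{equation}\label{e:sd}
c(u|_{Y_1})\,T(o)-(-1)^{|T(o)|}\,T(o)\,c(u|_{Y_0})
=(-1)^{|T|}\,T(\delta_uo)
\end{equation}
for all $u$ and $o$. One should think of $T(1)$ as the evolution operator,
and of $T(o)$ as the same operator with fermion fields inserted. For an
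isomorphism of germs, $L$ is the line of homogeneous module maps. For a
morphism with components of both kinds it is the tensor product.

\begin{prop}\label{p:line}
The space $L(X)$ is a homogeneous line. For a closed manifold $M$ it is
the dual of the determinant line of $P$, its parity is that of the index,
and $T(1)$ is the pairing of $T$ with $\det P$. The formula
$$(T'T)(o'\wedge o)=(-1)^{|T||o'|}\,T'(o')\,T(o)$$
defines associative isomorphisms $L(X')\otimes L(X)\cong L(X'\circ X)$,
and likewise $L(X)\otimes L(X')\cong L(X\sqcup X')$. For a bordism, every
$T(o)$ is of trace class.
\end{prop}

\begin{proof}
Equation \eqref{e:sd} says that $T$ is a map of graded modules, from
$\Oo(X)$ to $\Ff_1\widehat\otimes\Ff_0^*$, over the Clifford algebra
${\rm Cl}$ of $H^1(X)$. Suppose that $X$ has no closed component. The
space $\ker\Dd$ is isotropic and annihilates $1\in\Oo(X)$. The resulting
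map ${\rm Cl}/{\rm Cl}\cdot\ker\Dd\to\Oo(X)$ is an isomorphism, because on
associated graded spaces it is the exterior algebra of
$\Dd:H^1/\ker\Dd\cong L^2$. So $T\mapsto T(1)$ identifies $L(X)$ with the
vectors in $\Ff_1\widehat\otimes\Ff_0^*$ annihilated by the Cauchy data of
$X$, and these form a homogeneous line. A bounded right inverse of $\Dd$
shows also that $T$ is continuous in each source.

If $M$ is closed, let $N\cong(\ker\Dd)^*$ be the orthogonal complement of
the range of $\Dd$. The $\delta_u$ anticommute, and $\Oo(M)$ is freely
generated from $\Lambda N$ by those with $(N,u)=0$. The $\delta_u$ with
$u\in\ker\Dd$ act on $\Lambda N$ by contraction. Hence $T$ is determined
by its value on $\Lambda^{\max}N$, which is arbitrary, and
$$L(M)=\Lambda^{\max}\ker P\otimes\Lambda^{\max}\ker P^t .$$
The same argument removes the closed components of a general $X$ as a
tensor factor.

Under gluing, $\Oo(X'\circ X)=\Oo(X')\otimes\Oo(X)$, and the two terms of
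\eqref{e:sd} at the common boundary cancel. So $T'T\in L(X'\circ X)$.
(If some components have zero length, use that a partial contraction of
Hilbert--Schmidt tensors is Hilbert--Schmidt.) Let $T$ and $T'$ be
non-zero. By \eqref{e:sd} and irreducibility, the ranges of the $T(o)$
span a dense subspace and the $T'(o')$ have no common kernel. Thus
$T'T\ne0$. Disjoint unions are immediate. Finally, every bordism is a
composite of two, so $T(o)$ is a sum of products of Hilbert--Schmidt
operators.
\end{proof}

%% SECTION 3

\section{The Quillen metric and the Bismut--Freed connection}

Let $M$ be closed and $\Delta=P^*P$. The Quillen metric \cite{Qu} on
$L(M)$ is
$$\|T\|^2=|T(o_M)|^2/{\det}'_\zeta\Delta,$$
where $o_M$ is a unit vector in $\Lambda^{\max}N$.

Call a product $o$ of smooth sections $g_i$ of $E^*$ and $f_j$ of $F$ a
\emph{monomial}. If $T(o)\ne0$, the operator obtained by bordering $P$
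with the rows $g_i$ and the columns $f_j$ is invertible. The corner $G_o$
of its inverse is a parametrix for $P$, and \eqref{e:sd} gives
$$T(o\wedge g\wedge f)=T(o)\,\langle g,G_of\rangle .$$

A \emph{family} is a fibre bundle of closed manifolds with a horizontal
distribution and a $G$-connection on the total space. Along a path in the
base, the unitary connection of \cite{BF} on the bundles of $L^2$ sections
turns it into a family of operators $P_t$ between fixed Hilbert spaces.
The Bismut--Freed connection on $L$ is compatible with the Quillen metric,
and is given by
\begin{equation}\label{e:bf}
\frac{\nabla_tT}{T}=\frac d{dt}\log T_t(o)
-\fp_{s=0}\Tr\big(\dot P\,\Delta^{-s}G_o\big),
\end{equation}
where $\Delta^{-s}$ is the identity on $\ker\Delta$. If $o$ is formed from
the eigensections below a given level, this is the definition in
\cite{BF}. If $o$ is replaced by $o'$, then $G_o$ changes by an operator
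of finite rank, and by Cramer's rule both terms change by
$\Tr\dot P(G_{o'}-G_o)$. So any monomial with $T(o)\neq0$ may be used.

The next theorem makes no assumption on anomalies, on zero modes or on the
geometry at the cut.

\begin{thm}\label{t:split}
{\rm(a)} Let $X_t:\emptyset\to Y$ be a deformation which is constant near
$Y$, and let $v_t$ be a smooth generator of $L(X_t)$. Then
$\nabla_t(wv_t)/(wv_t)$ is the same for all $R:Y\to\emptyset$ and all
generators $w$ of $L(R)$. The same holds with the two sides exchanged.

{\rm(b)} For $X_0,X_1:\emptyset\to Y$ and $R_0,R_1:Y\to\emptyset$, and
generators $v_i\in L(X_i)$, $w_j\in L(R_j)$,
$$\|w_0v_0\|\,\|w_1v_1\|=\|w_0v_1\|\,\|w_1v_0\|.$$
\end{thm}

\begin{proof}
(a) Closed components of $X_t$ contribute equally for all $R$, so assume
there are none. We work at $t=0$ and compare two choices $(R_j,w_j)$. As
in Proposition~\ref{p:line}, there are monomials $o_j$ supported in the
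interior of $R_j$ with $w_j(o_j)v(1)\ne0$. Over $X$, the operators
$G_j=G_{o_j}$ are fundamental solutions of $P$. Their difference has a
smooth kernel in the interior, and $P(G_0-G_1)=0$ there. The two families
$\Delta^{-s}G_j$ have the same complete symbol over the interior of $X$,
so there they differ by a holomorphic family of smoothing operators.
Hence the finite parts in \eqref{e:bf} differ by $\Tr\dot P(G_0-G_1)$, and
we must prove that
\begin{equation}\label{e:var}
\frac d{dt}\log\frac{w_0(o_0)v_t(1)}{w_1(o_1)v_t(1)}
=\Tr\dot P(G_0-G_1).
\end{equation}

Let $\rho$ be a cutoff supported in the interior of $X$ and equal to $1$
near the support of $\dot P$. The operator $Q=\dot PG_0[P,\rho]$ has a
smooth kernel of compact support. If $P\psi=0$ then
$\rho\psi=G_0[P,\rho]\psi$, so $Q\psi=\dot P\psi$. Write
$Q=\sum f_k\otimes g_k$ with $\sum\|f_k\|\|g_k\|<\infty$, and put
$\kappa=\sum g_k\wedge f_k$. The vector $v(\kappa)$ is defined by
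continuity.

We claim that $v(\iota_u\kappa)=v(\dot\Dd u)$ for every
$u=(\psi,\varphi)$ in $\ker\Dd$. The $\psi$ components agree. The
remaining difference is, up to sign, $g=(Q-\dot P)^t\varphi$, which
annihilates all solutions of $P$. Write $g=P^t\varphi'$. By Green's
formula the boundary value of $\varphi'$ annihilates the Cauchy data of
$P$, so $v(g)=\pm c(\varphi')v(1)=0$. This proves the claim.

Every $u\in\ker\Dd$ extends to a smooth family $u_t\in\ker\Dd_t$, by
solving with the fundamental solution of $P_t$. Differentiate
$c(u_t)v_t(1)=0$ and $\Dd_tu_t=0$, and use \eqref{e:sd}. With
$\epsilon=(-1)^{|v|}$ we obtain
$$c(u)\dot v(1)=-\epsilon\,v(\Dd\dot u)=\epsilon\,v(\dot\Dd u)
=\epsilon\,v(\iota_u\kappa)=c(u)v(\kappa).$$
Therefore $\dot v(1)=v(\kappa)+a\,v(1)$ for a scalar $a$, and
$$\frac d{dt}\log w_j(o_j)v_t(1)=\Tr QG_j+a .$$
Since $G_0-G_1$ takes values in solutions,
$\Tr Q(G_0-G_1)=\Tr\dot P(G_0-G_1)$. This gives \eqref{e:var}. The proof
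for the other side is the same, using the dual module.

(b) Let $r(P)$ be the ratio of the two sides, which does not depend on the
generators. By (a), it is unchanged by deformations of $P$ supported away
from $Y$. By associativity, it is unchanged if the cut is moved to a
nearby parallel hypersurface $Y'$. A term of order zero is the sum of one
vanishing near $Y$ and one vanishing near $Y'$. So $r$ is unchanged when a
constant is added to an operator acting from a bundle to itself.

Clearly $r$ is multiplicative under direct sums. Also $r(P^*)=r(P)$, since
$P^t$ defines the same $\Dd$ as $P$ up to isomorphism and $P^*$ is its
complex conjugate. Thus for $\mu>0$
$$r(P)^2=r(A+i\mu),\qquad
A=\begin{pmatrix}0&P^*\\P&0\end{pmatrix}.$$
The four operators $A_{ij}+i\mu$ on the manifolds $R_j\circ X_i$ are
invertible, so by \eqref{e:cr}
$$r(A+i\mu)^2=|{\det}_F(1+K'K)|^2\,
\prod_{i,j}{\det}_\zeta(A_{ij}^2+\mu^2)^{-(-1)^{i+j}} .$$
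Let $\mu\to\infty$. The kernels of $K$ and $K'$ are restrictions to
$Y\times Y$ of differences of resolvent kernels. The resolvents have the
same parametrix with parameter near $Y$, so these kernels are
$O(\mu^{-\infty})$ with all derivatives, and the first factor tends to
$1$. By locality of the heat expansion,
$\theta(t)=\sum(-1)^{i+j}\Tr e^{-tA_{ij}^2}$ is $O(t^\infty)$ as $t\to0$.
The logarithm of the second factor is
$\int_0^\infty\theta(t)e^{-t\mu^2}\,dt/t$, which tends to $0$. Hence
$r(P)=1$.
\end{proof}

Call $Y$ \emph{bounding} if there is a bordism $\emptyset\to Y$. For a
bordism $X$ between bounding objects, close up both ends. By
Theorem~\ref{t:split}(a), this gives $L(X)$ a connection along
deformations that fix the boundary germs. It is independent of the
closings, and the isomorphisms of Proposition~\ref{p:line} are parallel.

We return to the Weyl operator of $V$, and say what is to be constructed.

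\begin{defn}\label{d:theory}
A \emph{Weyl theory} assigns a Fock module $\Ff(Y)$ to each object of
$\Bord$ and a non-zero even element $Z_X\in L(X)$ to each morphism,
invariantly under isomorphisms of $X$. It includes even isomorphisms of
modules $\Ff(Y\sqcup Y')\cong\Ff(Y)\widehat\otimes\Ff(Y')$ and
$\Ff(\emptyset)\cong\CC$, with the usual coherence for graded symmetry.
We require that
$$Z_{X'\circ X}=Z_{X'}Z_X,\qquad Z_{X\sqcup X'}=Z_X\otimes Z_{X'},$$
and that the \emph{partition function} $M\mapsto Z_M$ be a smooth section
of $L$ in every family of closed manifolds.
\end{defn}

In particular $X\mapsto Z_X(1)$ is a symmetric monoidal functor which
takes bordisms to trace class operators. It follows formally that gluing
an outgoing boundary to an incoming one corresponds to the supertrace
\cite{ST}.

%% SECTION 4

\section{Mapping tori and the bordism category}

Let $\Cc$ be the topological cobordism category of $d$-manifolds with
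structure $B_d=B{\rm Spin}(d)\times BG$, and let $MT(d)$ be the Thom
spectrum of minus the tautological bundle on $B_d$. Galatius, Madsen,
Tillmann and Weiss \cite{GMTW} prove that
$B\Cc\simeq\Omega^{\infty-1}MT(d)$. On the space of closed manifolds
$\Cc(\emptyset,\emptyset)\to\Omega B\Cc$ the equivalence is the
Pontryagin--Thom map. We give the objects the discrete topology, which
does not change the homotopy type \cite[\S5]{ER}.

Let $\Cob$ be the ordinary category obtained by passing to path components
of the morphism spaces. It is equivalent to the category of types of
bordisms. It is also equivalent to the category with the objects of
$\Bord$ whose morphisms are bordisms up to deformation, because metrics
and connections with given boundary germs form a non-empty convex set. Let
$\Cob_0$ be the full subcategory of bounding objects. Each of these has
morphisms both from and to $\emptyset$, so $\pi_1B\Cob_0$ is generated by
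closed manifolds and is abelian.

Write $\Omega_n=\Omega_n^{\rm Spin}(BG)$. From \cite{GMTW} we also take
the exact sequence
\begin{equation}\label{e:seq}
\pi_1^s(B_{n+1\,+})\to\pi_1MT(n)\to\pi_0MT(n+1)\to\ZZ
\to\pi_0MT(n)\to\Omega_n\to0 .
\end{equation}
The first and fourth maps are given by the universal $S^n$-bundle, and the
second takes a family over the circle to its total space. The group
$\pi_0MT(n)$ is generated by closed manifolds, and in it
$[\partial N]=\chi(N)[S^n]$ for every compact $(n+1)$-manifold $N$; see
\cite[Appendix A]{Eb}.

The use of open books in the next proof goes back to the study of cutting
and pasting groups \cite{Ne}.

\begin{prop}\label{p:tori}
Let $d$ be even. Every class in $\Omega_{d+1}$ is represented by the total
space of a family over the circle. The group $\pi_2B\Cc$ is a torsion
group, and it is generated by families over the circle. Moreover
$\pi_2B\Cob_0=0$.
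\end{prop}

\begin{proof}
Let $\mathcal M\subset\pi_0MT(d+1)$ be generated by total spaces of
families over the circle. Every closed oriented manifold $W$ of odd
dimension at least three is an open book, by Alexander \cite{Al} and Quinn
\cite{Qn}:
$$W=N_\phi\cup(\partial N\times D^2),$$
where $N_\phi$ is the mapping torus of a diffeomorphism of the page $N$
fixing the boundary. The spin structure and $G$-bundle on
$\partial N\times D^2$ are pulled back from $\partial N$. So $N_\phi$ and
$N\times S^1$, with the bounding circle, have the same boundary as
manifolds with structure. Close up each of them with
$\partial N\times D^2$ and with the reverse of $N\times S^1$. Since
$\pi_0MT(d+1)$ is the abelian fundamental group of a cobordism category,
$$[W]+[DN\times S^1]=[(DN)_{\phi\cup1}]+[\partial(N\times D^2)],$$
where $DN$ is the double. Thus $[W]-\chi(N)[S^{d+1}]\in\mathcal M$, which
proves the first assertion.

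Now $2[S^{d+1}]=0$, because $\chi(S^{d+2})=2$. Apply the last relation to
the Milnor open book of $z_0^2+\dots+z_{d/2}^2$ on $W=S^{d+1}$. Its page
is homotopy equivalent to a sphere and has even Euler characteristic, so
$[S^{d+1}]\in\mathcal M$. Therefore $\mathcal M=\pi_0MT(d+1)$.

By \eqref{e:seq}, $\pi_2B\Cc=\pi_1MT(d)$ is then generated by families
over the circle together with the image of
$\pi_1^s(B_{d+1\,+})=H_1(B_{d+1})\oplus\ZZ/2$. The first summand gives
$S^d$-bundles over the circle. The second gives the family which exchanges
two copies of $S^d$. So families generate. The group is torsion because
its rationalization is $H_{d+1}(B_d;{\bf Q})$, and the rational homology
of $B_d$ lies in even degrees.

The map of nerves from $\Cc$ to $\Cob$ is a bijection in degree zero and
is $1$-connected in every degree. Its realization is therefore
$2$-connected \cite[\S2]{ER}, and in particular onto on $\pi_2$. Families
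over the circle map to zero, since $\Cob(\emptyset,\emptyset)$ is
discrete.
\end{proof}

\begin{cor}\label{c:split}
A central extension of $\Cob_0$ by $\CC^\times$ splits if the
endomorphisms of $\emptyset$ in the extension commute.
\end{cor}

\begin{proof}
Extensions are classified by $H^2(B\Cob_0;\CC^\times)$. Since $\pi_2=0$,
the class is pulled back from a central extension of the group
$\pi_1B\Cob_0$. That extension is generated by endomorphisms of
$\emptyset$, so it is abelian. It splits because $\CC^\times$ is
divisible.
\end{proof}

%% SECTION 5

\section{Reflection positivity}

Call $Y$ a \emph{product object} if the metric and connection of its germ
are those of $Y\times\RR$. For a morphism $X:Y_0\to Y_1$ of product
objects, let $X^\dagger:Y_1\to Y_0$ be its mirror image. The reflection of
the germs is lifted to spinors by $\gamma(\nu)$. Then
$X^{\dagger\dagger}=X$, and the Weyl operator of $X^\dagger$ is
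$P^*:F\to E$.

The Hermitian metrics give antilinear maps $u\mapsto u^\dagger$ and
$f\mapsto f^\dagger$ from fields and sources on $X$ to those on
$X^\dagger$. They satisfy
$$(f^\dagger,u^\dagger)=\overline{(f,u)},\qquad
\Dd u^\dagger=-(\Dd u)^\dagger,\qquad
b_Y(u^\dagger,u)=\|u\|^2_{L^2(Y)} .$$
Taking $C$ to be a spectral projection, we see that a Fock module for a
product object has an inner product with $c(u)^*=c(u^\dagger)$. It is
unique up to a positive factor. Extend $\dagger$ to an antilinear
anti-automorphism of the exterior algebra, and for even $T\in L(X)$ put
$T^\dagger(o^\dagger)=T(o)^*$. The adjoint of \eqref{e:sd} shows that
$T^\dagger\in L(X^\dagger)$. This operation reverses composition and
preserves tensor products. On closed manifolds it preserves the Quillen
norm and conjugates \eqref{e:bf}.

A Weyl theory is \emph{unitary} if these inner products can be chosen,
compatibly with disjoint unions, so that $Z_{X^\dagger}=Z_X^\dagger$ for
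all morphisms of product objects.

If $X:\emptyset\to Y$ has no closed component, the Weyl operator on the
double $DX=X^\dagger\circ X$ is invertible \cite{BW}. So $Z_{DX}(1)\ne0$
in any Weyl theory, and unitarity requires this number to be positive. The
handle argument below is of the kind used for invertible topological
theories in \cite{FH,Yo}. Its analytic input is the positivity of
\eqref{e:cr} for mirror symmetric data.

\begin{prop}\label{p:pos}
In a Weyl theory with parallel partition function there is a constant
$\lambda\in U(1)$ such that $Z_{DX}(1)$ has phase $\lambda^{\chi(X)}$ for
every such $X$.
\end{prop}

\begin{proof}
Let $\pi(X)$ be the phase. Along a deformation of $X$, including its
boundary, the finite part in \eqref{e:bf} for $DX$ and $o=1$ is real,
because $DX\cong(DX)^\dagger$. So $\pi(X)$ depends only on the type of
$X$.

Let $X_{ij}=X_i'\cup_\Sigma X_j''$ for $i,j=0,1$. Here $\Sigma$ is a
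hypersurface which is a product near the mirror $\partial X_{ij}$, and
each of its components meets the mirror. We claim that
\begin{equation}\label{e:phase}
\pi(X_{00})\,\pi(X_{11})=\pi(X_{01})\,\pi(X_{10}).
\end{equation}
Cut the four doubles along the closed hypersurface $D\Sigma$. It is enough
to show that the determinant \eqref{e:cr} of the resulting Cauchy data
spaces $W_i,U_j$ is positive.

A solution on $DX_i'$ is the same as a solution of $D\psi=0$ in
$S\otimes V$ on $X_i'$ with $\gamma(\nu)\psi=\psi$ on the mirror. Let $n$
be the normal to $\Sigma$ pointing out of $X_i'$. For two such solutions
Green's formula gives
\begin{equation}\label{e:krein}
\int_\Sigma\langle\gamma(n)\psi,\psi\rangle
=-\int_{\rm mirror}|\psi|^2,\qquad
\int_\Sigma\langle\gamma(n)\psi,\Gamma\psi'\rangle=0 .
\end{equation}
For the second identity, $\Gamma\psi'$ is a solution which lies in the
opposite eigenspace of $\gamma(\nu)$ on the mirror. By unique
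continuation, the form $\int_\Sigma\langle\gamma(n)\,\cdot,\cdot\rangle$
is negative definite on $W_i$. In the same way it is positive definite on
$U_j$. Since $W_i\oplus U_j=H$, both subspaces are maximal semidefinite.

Write elements of $H=L^2(\Sigma,S\otimes V)$ as pairs $(x,y)$ in the $-1$
and $+1$ eigenspaces of $\gamma(n)$, and identify these eigenspaces by
$\Gamma$. Then
$$W_i=\{(x,A_ix)\},\qquad U_j=\{(B_jy,y)\},$$
where $A_i$ and $B_j$ strictly decrease the norm of each non-zero vector.
They are self-adjoint by the second identity in \eqref{e:krein}. The
difference $A_1-A_0$ is of trace class, since $W_1$ is the graph of a
smoothing operator over $W_0$. In these coordinates
$$C_{01}C_{10}|_{W_0}
=(1-B_1A_0)^{-1}(1-B_1A_1)(1-B_0A_1)^{-1}(1-B_0A_0).$$
Put $A_t=(1-t)A_0+tA_1$. The operator $1-B_jA_t$ is injective and is a
compact perturbation of an invertible operator, so it is invertible. Hence
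$${\det}_F\big((1-B_jA_0)^{-1}(1-B_jA_1)\big)
=\exp\Big(-\int_0^1\Tr(1-B_jA_t)^{-1}B_j(A_1-A_0)\,dt\Big).$$
This is positive, because $(1-B_jA_t)^{-1}B_j$ and $A_1-A_0$ are
self-adjoint. So \eqref{e:phase} holds.

Suppose now that a $k$-handle is attached to $X$, with $1\le k\le d-1$.
Take $X_0''$ to be a half tubular neighbourhood of the attaching sphere
and $X_1''$ its union with the handle. The latter is contractible, so the
type of this pair depends only on $k$. By \eqref{e:phase}, the attachment
multiplies $\pi$ by a constant $\lambda_k$. A $0$-handle multiplies $\pi$
by $\lambda_0=\pi(D^d)$. Cancelling pairs of handles give
$\lambda_k\lambda_{k+1}=1$ for $0\le k\le d-2$. Since $X$ has a handle
decomposition without $d$-handles, $\pi(X)=\lambda_0^{\chi(X)}$.
\end{proof}

%% SECTION 6

\section{The sewing theorem}

Let $\mathcal I$ be the component of degree $d+2$ of
$\hat A\,({\rm ch}\,V^+-{\rm ch}\,V^-)$, regarded as an invariant
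polynomial. Bismut and Freed \cite{BF} prove that the curvature of $L$ is
$\pm2\pi i$ times the fibre integral of $\mathcal I$. They also prove that
the holonomy of a family over the circle is the adiabatic limit of
$\exp(\pm2\pi i\,\xi)$ on its total space, where the circle has the
bounding spin structure; see \cite{DF} for this form of the statement.

\begin{lem}\label{l:poly}
If $L$ is topologically trivial in every family, then $\mathcal I=0$.
\end{lem}

\begin{proof}
We must show that ${\rm str}_V(x^j)=0$ on the Lie algebra of $G$ whenever
$d+2-2j=4m\ge0$. Let $N$ be a product of $m$ K3 surfaces, so that
$\hat A(N)\ne0$. For $j\ge1$ take the family $T^{2j}\times N\to T^2$. Give
it the $G$-bundle induced, through a cocharacter $x$, by a line bundle on
$T^{2j}$ with $c_1^j\ne0$. The degree of $L$ is a non-zero multiple of
${\rm str}_V(x^j)$. So this polynomial vanishes on all cocharacters, and
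hence identically. For $j=0$ take the trivial $G$-bundle on the product of
$m-1$ K3 surfaces with a surface bundle of non-zero signature \cite{At}.
Such a bundle has a vertical spin structure after passing to a finite
cover of the base. The degree of $L$ is a non-zero multiple of
$\dim V^+-\dim V^-$.
\end{proof}

\begin{thm}\label{t:main}
Let $d\ge2$ be even, $G$ a compact Lie group and $V$ a graded unitary
representation of $G$. The following are equivalent.
\begin{enumerate}
\item[(i)] A Weyl theory exists.
\item[(ii)] The Bismut--Freed connection has trivial holonomy in every
family of closed $d$-manifolds.
\item[(iii)] $\exp(2\pi i\,\xi(W))=1$ for every closed $(d+1)$-manifold
$W$.
\item[(iv)] There is a unitary Weyl theory whose partition function is
parallel and has Quillen norm one. In particular
$|Z_M(1)|^2=\det_\zeta P^*P$, understood as zero if $P$ is not invertible.
\end{enumerate}
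When these conditions hold, the isomorphism classes of theories as in
{\rm(iv)} form a torsor under
${\rm Hom}(\Omega_d^{\rm Spin}(BG),U(1))$.
\end{thm}

\begin{proof}
That (iv) implies (i) is clear, and (iii) implies (ii) by the holonomy
theorem.

\medskip\noindent\emph{{\rm(ii)} implies {\rm(iii)}.}
By Lemma~\ref{l:poly} we have $\mathcal I=0$. By the Atiyah--Patodi--Singer
theorem \cite{APS}, $\exp(2\pi i\,\xi)$ is then a character of
$\Omega_{d+1}$. It is trivial on total spaces of families over the circle,
by the holonomy theorem. By Proposition~\ref{p:tori} it is trivial.

\medskip\noindent\emph{{\rm(i)} implies {\rm(ii)}.}
The partition function trivializes $L$, so $\mathcal I=0$ and the
connection is flat in every family. Flatness over the product of the base
with an interval shows that it does not depend on the horizontal data. The
form $\alpha=\nabla Z/Z$ is closed, and it is enough to show that its
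periods vanish.

Using the connections of Section~3, $\alpha$ is also defined on families
of bordisms between fixed bounding objects. It is closed, and
$$\alpha(X'\circ X)=\alpha(X')+\alpha(X).$$
Choose for $B_d$ a direct limit of manifolds with a universal connection.
A smooth family of morphisms of $\Cc$ is then a family of bordisms with
metrics and connections. Integrating $\alpha$ over smooth paths gives a
cocycle of bidegree $(1,1)$ on the nerve of the bounding component of
$\Cc$, and so a class in its second cohomology with coefficients in $\CC$.
The value of this class on the element of $\pi_2B\Cc$ defined by a family
over the circle is the period of $\alpha$. That element has finite order
by Proposition~\ref{p:tori}, so the period is zero.

\medskip\noindent\emph{{\rm(ii)} implies {\rm(iv)}: the partition
function.}
Exchanging two copies of $M$ acts on $L(M\sqcup M)$ by $(-1)^{{\rm ind}P}$.
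So by (ii) every $L(M)$ is even. For each bounding $Y$ choose a Fock
module, graded so that $L(X)$ is even for one $X:\emptyset\to Y$. Closing
up shows that $L(X)$ is then even for all bordisms between bounding
objects.

The connections on these lines have no holonomy, so the lines of
deformation equivalent bordisms are canonically identified. Their non-zero
elements form a central extension of $\Cob_0$ by $\CC^\times$. The
endomorphisms of $\emptyset$ commute because the lines are even. By
Corollary~\ref{c:split} the extension splits. We obtain parallel
generators $Z_M$ of $L(M)$, invariant under isomorphisms, such that the
function $z(T)=T/Z_M$ satisfies
\begin{equation}\label{e:four}
z(w_0v_0)\,z(w_1v_1)=z(w_0v_1)\,z(w_1v_0)
\end{equation}
for all even generators as in Theorem~\ref{t:split}(b). By that theorem,
\eqref{e:four} remains true when $Z_M$ is divided by its norm. So we may
assume that $\|Z_M\|=1$.

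\medskip\noindent\emph{The state spaces.}
We now include objects which do not bound. Let $\mathcal B$ be the
symmetric monoidal category whose objects are pairs $(Y,\Ff)$, with $\Ff$
any Fock module for $Y$. Its morphisms are isomorphism classes of pairs
$(X,T)$ with $T\in L(X)$ even and non-zero. Let $\Pi$ be the groupoid
obtained by inverting all morphisms. A bent collar gives each object a
tensor inverse, so $\Pi$ is a Picard groupoid.

Every object in the component of the unit has morphisms $v_Y$ from the
unit and $w_Y$ to it. Normalize them by $z(w_Yv_Y)=1$, taking the identity
for the unit itself. By \eqref{e:four}, the formula
$T\mapsto z(w_{Y_1}Tv_{Y_0})$ respects composition. So $z$ extends to a
character of $\pi_1\Pi$.

We use the universal property of super lines \cite[\S5]{FH}: isomorphism
classes of symmetric monoidal functors from a Picard groupoid $\Pi$ to
complex super lines correspond bijectively to homomorphisms
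$\pi_1\Pi\to\CC^\times$. Let $\ell$ correspond to $z$. Then
$\ell(X,aT)=a\,\ell(X,T)$ for $a\in\CC^\times$. The empty object with an
odd line as its module has self-symmetry $-1$, so $\ell$ sends it to an
odd line. Hence for each $Y$, exactly one of the two gradings of a Fock
module makes $\ell(Y,\Ff)$ even. Objects with this grading form a monoidal
subcategory. Between them every $L(X)$ is even, since $\ell$ takes
morphisms to even isomorphisms. On this subcategory put
$$\Ff(Y)=\Ff\otimes\ell(Y,\Ff)^{-1},\qquad
Z_X=T\otimes\ell(X,T)^{-1}.$$
The element $Z_X$ does not depend on $T$. Taking $X$ to be the identity
shows that $\Ff(Y)$ does not depend on $\Ff$, up to a canonical
isomorphism. This is a Weyl theory with partition function $Z_M$.

\medskip\noindent\emph{Unitarity.}
Choose inner products for connected product objects, and extend them to
disjoint unions. Define $p(X)\in\CC^\times$ by
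$Z_{X^\dagger}=p(X)Z_X^\dagger$. It is multiplicative under composition
and disjoint union. Also $p(X)$ and $p(X^\dagger)$ have the same phase,
and $|p(M)|=1$ for closed $M$.

If $X:\emptyset\to Y$ has no closed component, then
$Z_{DX}(1)=p(X)\|Z_X(1)\|^2$. So $p(X)$ has phase $\lambda^{\chi(X)}$ by
Proposition~\ref{p:pos}. This formula for the phase extends to closed
manifolds by cutting out a disc from each component. It extends to all
morphisms by composing with a bent cylinder at the incoming boundary. Here
we use that $\chi$ is additive under composition, as $d-1$ is odd.
Replacing $Z_X$ by $\lambda^{-\chi(X)/2}Z_X$, for a fixed square root of
$\lambda$, we may assume that $p>0$. Then $p=1$ on closed manifolds.

For bounding $Y$, the number $q(Y)=p(X)$ is therefore independent of
$X:\emptyset\to Y$. The group $\Omega_{d-1}$ is torsion, so taking roots
extends $q$ to a multiplicative function on all product objects, with
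$p(X)=q(Y_1)/q(Y_0)$. Multiplying the inner product of $\Ff(Y)$ by $q(Y)$
makes $p=1$. This proves (iv).

\medskip\noindent\emph{Classification.}
Every Weyl theory arises from a functor $\ell$ as above, by taking
$\ell(Y,\Ff)$ to be the line of module maps $\Ff(Y)\to\Ff$. So it is
determined up to isomorphism by its partition function. The ratio of two
partition functions as in (iv) is a $U(1)$-valued function of the type of
$M$ which satisfies \eqref{e:four}. It is thus a character of
$\pi_1B\Cob_0=\pi_0MT(d)$. By unitarity it is trivial on the double $S^d$,
so by \eqref{e:seq} it is a character of $\Omega_d$. Conversely,
multiplying $Z_M$ by a character of $\Omega_d$ preserves \eqref{e:four}
and leaves $\lambda=1$. The last two steps then give a theory as in (iv).
\end{proof}

For $d=4$ and one doublet of $SU(2)$, condition (ii) fails by Witten's
anomaly \cite{Wi82}. So there is no Weyl theory, although $\mathcal I=0$.
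For the fermions observed in nature the outcome is the opposite.

\begin{cor}
Let $d=4$, and let $G$ be $SU(5)$ or the quotient of
$SU(3)\times SU(2)\times U(1)$ by a subgroup of the usual central $\ZZ/6$.
Any number of generations of Standard Model fermions define a unitary Weyl
theory on spin four-manifolds with arbitrary metric and $G$-connection,
with parallel partition function of Quillen norm one.
\end{cor}

\begin{proof}
One generation is the pullback of the representation
$\overline{\CC^5}\oplus\Lambda^2\CC^5$ along a homomorphism $G\to SU(5)$.
Condition (iii) is preserved by pullbacks and direct sums, so we may take
$G=SU(5)$. For this representation ${\rm ch}_1={\rm ch}_3=0$, so
$\mathcal I=0$ and $\exp(2\pi i\,\xi)$ is a character of
$\Omega_5^{\rm Spin}(BSU(5))$. This group is zero \cite{GM}.
\end{proof}

%% BIBLIOGRAPHY

\end{document}
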